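\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theor]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Bl}{\mathbb B}
\newcommand{\e}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\ee}{\mathrm e}
\newcommand{\da}{\tilde a}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\Rc}{\mathcal R}
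\newcommand{\Sc}{\mathcal S}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Wc}{\mathcal W}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\Ss}{\mathsf S}
\newcommand{\nn}{\mathsf n}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\HS}{{\mathrm{HS}}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[Eigenvalue fluctuations beyond the mean free path]{Eigenvalue fluctuations for random elliptic operators beyond the mean free path}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the spectrum of the discrete elliptic operator with independent random conductances, of arbitrary fixed contrast, on a torus of side $L$ in dimension $d\ge2$. Gaussian fluctuations are known for elliptic eigenvalues of fixed index. We prove a quantitative central limit theorem for every eigenvalue of index between $L^{d^2/(d+1)+\delta}$ and $L^d/(\log L)^C$, a range in which the sample is larger than the mean free path. The result is pathwise: to leading order, all these eigenvalues have the same relative fluctuation, which is the spatial average of the trace of the homogenization commutator, suitably normalized. Along the way, we prove Weyl's law in windows of polylogarithmically many eigenvalues and the complete delocalization of the eigenfunctions.
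\end{abstract}

\maketitle

\section{Introduction}
Let $a=\{a_e\}_e$ be independent and identically distributed conductances on the edges of $\Z^d$, $d\ge2$, with values in $[\nu,1]$ for some $\nu>0$. The contrast $1/\nu$ is arbitrary; the precise assumptions are in Section~\ref{sec:as}. We identify the torus $\T=(\Z/L\Z)^d$ with the box $[-\frac L2,\frac L2)^d\cap\Z^d$ and consider the operator
\[H=\nabla^*a\nabla\quad\text{on $\ell^2(\T)$},\]
with eigenvalues $0=\lambda_1<\lambda_2\le\ldots\le\lambda_{L^d}$. The effective conductance of the sample is
\[\bar a_L:=\frac1{dL^d}\sum_{\alpha=1}^d\min_{\varphi:\T\to\R}\sum_ea_e(\ee_\alpha+\nabla\varphi)(e)^2,\]
and it converges as $L\uparrow\infty$ to the homogenized coefficient $\bar a$. In terms of the minimizers $\varphi_\alpha$, and of the homogenization commutator $\Xi_\alpha:=(a-\bar a)(\ee_\alpha+\nabla\varphi_\alpha)$ of Duerinckx, Gloria, and Otto~\cite{DGO}, we have
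\[\bar a_L-\bar a=\frac1{dL^d}\sum_{x\in\T}\tr\Xi(x).\]

By ellipticity, the $k$th mode has frequency $\om=\lambda_k^{1/2}\simeq k^{1/d}/L$ for $k\ge2$. The homogenization regime $\om\ll1$ thus consists of all indices $k\ll L^d$. For \emph{fixed} $k$, Duerinckx~\cite{D} answered a question of Biskup, Fukushima, and K\"onig~\cite{BFK} by proving a central limit theorem for simple Dirichlet eigenvalues in the continuum. Their fluctuations are those of the commutator tested against the homogenized eigenfunction. The proof relies on the two-scale expansion of that eigenfunction, which is not expected to hold for most modes. Indeed, Rayleigh's law predicts that a wave of frequency $\om$ is scattered after a distance $\om^{-d-1}$, and this mean free path is shorter than $L$ as soon as $k\gg L^{d^2/(d+1)}$. Here we treat this multiple-scattering range,
\begin{equation}\label{eq:range}
L^{\frac{d^2}{d+1}+\delta}\,\le\,k\,\le\,L^d(\log L)^{-C_0},
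\end{equation}
and we obtain two results.
\begin{enumerate}[(i)]
\item The eigenvalues obey the homogenized Weyl law in windows of polylogarithmically many level spacings. The normalized eigenfunctions are bounded by $L^{-d/2}$ up to logarithms.
\smallskip
\item Every eigenvalue in the range~\eqref{eq:range} has Gaussian fluctuations, and a single random variable drives them all: simultaneously in $k$,
\begin{equation}\label{eq:intro}
\frac{\lambda_k}{\E[\lambda_k]}\,=\,\frac{\bar a_L}{\E[\bar a_L]}+o(L^{-\frac d2}),
\end{equation}
while $\bar a_L$ has Gaussian fluctuations of exact order $L^{-d/2}$.
\end{enumerate}
To leading order, this whole part of the spectrum thus fluctuates by a random dilation.

\medskip
Let us place these results in the literature on spectral statistics. The central limit theorems of~\cite{BFK,D}, and the recent one for the crushed ice problem~\cite{BF}, concern finitely many eigenvalues of fixed index. Gaussian fluctuations of high-index eigenvalues, or of the counting function with a sharp cutoff, are classical for random matrices~\cite{Gus} and in dimension one~\cite{Rez}. We know of no such result for random elliptic operators with $d\ge2$. The fluctuations in~\eqref{eq:intro} extend over many level spacings. They come on top of the conjectured local GOE statistics, which we do not address. The central limit theorem for effective conductances is due to~\cite{BSW,Ros,GN}. For low-energy eigenfunctions at fixed contrast, Duerinckx and Gloria~\cite{DG} bounded the localization length from below by a fixed power of the inverse energy. On the lattice, item~(i) gives a stretched exponential, cf.~Corollary~\ref{cor:loc}.

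Delocalization has recently been understood for the Anderson model at \emph{weak disorder}. After the work of Black, Drogin, and Hern\'andez~\cite{BDH}, the preprint~\cite{OAI} obtained absolutely continuous spectrum for $d\ge3$, and Yang and Yin~\cite{YY} proved a local law and GOE statistics on tori of polynomial size for $d\ge3$. These last two works follow the resolvent along a stochastic characteristic flow, as in~\cite{vSW,YauYin}. They close the estimates by tracking the fourth moment of the resolvent and the inverse of the graph Laplacian built on its squared entries. This scheme is due to~\cite{OAI} and is explained in~\cite[Section~1.2]{YY}. Our Section~\ref{sec:law} is a version of it, proved in full. Characteristic flows have also been used for central limit theorems in random matrix theory, e.g.~\cite{HL}.

There are two new steps. The first is needed because our operator has no small coupling constant. We replace it by an operator-valued homogenization commutator, which carries the same spectral information at a given energy and is small by homogenization. We then let this commutator, rather than the conductances, evolve as a martingale. The second step is needed because the error in the local law is far larger than the fluctuations that we want to identify. We therefore run the flow on a log-determinant. Its martingale part is, to leading order, the Clark--Ocone representation of $\bar a_L$, and we show that its drift has smaller fluctuations.

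\medskip
Section~\ref{sec:res} contains the assumptions and the statements. The results that we borrow are collected in Section~\ref{sec:tools}, and all proofs are in Section~\ref{sec:proofs}.

\subsection*{Notation}
\begin{enumerate}[$\bullet$]
\item We fix a small $\delta>0$ and take $L$ large. Constants $C,c$, and those implicit in $\lesssim,\simeq,O(\cdot)$, depend only on $d,\delta$ and on the function $a_0$ in~\eqref{eq:as}. The letter $\Lambda$ stands for a factor $(\log L)^C$, which may change from line to line.
\item An event holds with overwhelming probability (w.o.p.) if its complement has probability $O_n(L^{-n})$ for all $n$. For deterministic $Y>0$, we write $X\prec Y$ or $X=O_\prec(Y)$ if $\|X\|_{L^{n\log L}(\Omega)}\lesssim_n\Lambda Y$ for all $n$. This relation is stable under sums, products, conditional expectations, and maxima of $L^C$ terms. It implies $|X|\le\Lambda Y$ w.o.p., and the converse holds if $|X|\le L^CY$ surely.
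\item The edge $e=(x,i)$ joins $x_e:=x$ to $x+\ee_i$, and $\nabla u(e)=u(x+\ee_i)-u(x)$. Functions on edges are viewed as vector fields. Balls are denoted by $\Bl_r(x)$, the Frobenius norm by $|\cdot|$, and the operator norm by $\|\cdot\|$. Inequalities between operators are meant in the sense of forms.
\end{enumerate}

\section{Main results}\label{sec:res}

\subsection{Assumptions}\label{sec:as}
Let $\{G_e\}_e$ be independent standard Gaussian variables, and let
\begin{equation}\label{eq:as}
a_e=a_0(G_e),\qquad a_0\in C^2_b(\R),\qquad\nu\le a_0\le1,\qquad a_0'>0.
\end{equation}
This is a discrete analogue of the Gaussian model in~\cite{D}. It includes conductances uniformly distributed in $[\nu,1]$. We set
\[N(E):=\#\{k:\lambda_k\le E\},\qquad\bar N(E):=c_WL^dE^{\frac d2},\]
where $c_W$ is $(2\pi)^{-d}$ times the volume of $\{\kappa\in\R^d:\bar a|\kappa|^2\le1\}$. The energies corresponding to~\eqref{eq:range} are, up to changing $\delta$ and $C_0$, those in
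\[\mathcal I_L:=\big[L^{-\frac2{d+1}+\delta},(\log L)^{-C_0}\big].\]
In all statements, $C_0$ is a large enough constant.

\begin{rem}[Scope]
We use the lattice structure and the periodic boundary conditions in the proofs. We do not treat the continuum Dirichlet problem, nor indices below the range~\eqref{eq:range}.
\end{rem}

\subsection{Local Weyl law and delocalization of eigenfunctions}
In our first result, both the size of the spectral windows and the bound on eigenfunctions are optimal up to logarithms.

\begin{theor}\label{th:weyl}
With overwhelming probability, for all $E\le E'$ in $\mathcal I_L$,
\begin{equation}\label{eq:weyl}
N(E')-N(E)=\big(1+O(\tfrac1{\log L})\big)\big(\bar N(E')-\bar N(E)\big)+O\big((\log L)^{C_0}\big),
\end{equation}
and every eigenfunction $\psi$ of $H$ with eigenvalue in $\mathcal I_L$ satisfies
\begin{equation}\label{eq:deloc}
\|\psi\|_\infty\le(\log L)^{C_0}L^{-\frac d2}\|\psi\|_{\ell^2}.
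\end{equation}
\end{theor}

\begin{cor}\label{cor:loc}
There are $c>0$ and a random $E_0>0$ such that almost surely any normalized eigenfunction $\psi\in\ell^2(\Z^d)$ of $\nabla^*a\nabla$ with eigenvalue $0<E<E_0$ satisfies
\[\textstyle\sum_{|x|\le\exp(E^{-c})}|\psi(x)|^2\le\exp(-E^{-c}).\]
\end{cor}

\subsection{Eigenvalue fluctuations}
Our main result is stated in terms of the normalized fluctuation of the effective conductance,
\[X_L:=L^{\frac d2}\,\frac{\bar a_L-\E[\bar a_L]}{\bar a}=\frac{L^{-\frac d2}}{d\bar a}\sum_{x\in\T}\big(\tr\Xi(x)-\E[\tr\Xi(x)]\big).\]

\begin{theor}\label{th:fluct}
For all $q<\infty$,
\begin{equation}\label{eq:path}
\bigg\|\max_k\Big(\frac{L^d}k\Big)^{\frac1{50d}}\,\Big|L^{\frac d2}\,\frac{\lambda_k-\E[\lambda_k]}{\E[\lambda_k]}-X_L\Big|\bigg\|_{L^q(\Omega)}\lesssim_q1,
\end{equation}
where the maximum runs over all $k$ in~\eqref{eq:range}. Likewise, for all $E\in\mathcal I_L$,
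\begin{equation}\label{eq:count}
\Big\|L^{\frac d2}\,\frac{N(E)-\E[N(E)]}{\bar N(E)}+\frac d2X_L\Big\|_{L^q(\Omega)}\lesssim_qE^{\frac1{100}}.
\end{equation}
Moreover, there is $\varsigma>0$, depending only on $d$ and $a_0$, such that for all $k$ in~\eqref{eq:range},
\begin{equation}\label{eq:clt}
W_2\Big(L^{\frac d2}\,\frac{\lambda_k-\E[\lambda_k]}{\E[\lambda_k]}\,;\,\mathcal N(0,\varsigma^2)\Big)\lesssim\Big(\frac k{L^d}\Big)^{\frac1{50d}}
\end{equation}
in the $2$-Wasserstein distance.
\end{theor}

\begin{rem}
The variance $\varsigma^2$ is given by~\eqref{eq:var} below. By~\eqref{eq:count},
\[\operatorname{Var}N(E)=(1+o(1))\tfrac{d^2}4\varsigma^2L^{-d}\bar N(E)^2\simeq E^{\frac d2}\bar N(E).\]
This is much smaller than the variance $\bar N(E)$ of a Poisson process, and much larger than the logarithmic variance of GOE eigenvalue counts. The exponents $\frac1{50d}$ and $\frac1{100}$ are not optimized.
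\end{rem}

\section{Main tools}\label{sec:tools}

\subsection{Tools from quantitative homogenization theory}
Let $\varphi_\alpha^\infty$ be the whole-space corrector: it solves $\nabla^*a(\ee_\alpha+\nabla\varphi^\infty_\alpha)=0$ on $\Z^d$, its gradient is stationary, centered, and square-integrable, and $\varphi_\alpha^\infty(0)=0$. By definition, $\E[a(\ee_\alpha+\nabla\varphi_\alpha^\infty)]=\bar a\ee_\alpha$. The only quantitative result that we need is the large-scale Lipschitz estimate of Armstrong and Dario, in the case when all edges are open.

\begin{theor}[{\cite[Theorem~2(iii), $k=0$, and the ensuing gradient bound]{AD}}]
There are $s>0$ and a random variable $\mathcal X$ with $\E[\exp(\mathcal X^s/C)]\le2$ such that, if $\mathcal X\le r'\le r$ and $\nabla^*a\nabla u=0$ in $\Bl_r$, then $\fint_{\Bl_{r'}}|\nabla u|^2\lesssim\fint_{\Bl_r}|\nabla u|^2$.
\end{theor}

Hence there is a stationary field $K_x\ge1$, with $\|K_x\|_{L^p(\Omega)}\lesssim p^C$, such that
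\begin{equation}\label{eq:mv}
|\nabla u(x)|\le K_x\Big(\fint_{\Bl_r(x)}|\nabla u|^2\Big)^\frac12\qquad\text{if $\nabla^*a\nabla u=0$ in $\Bl_r(x)$.}
\end{equation}
Balls of radius at most $L/4$ in $\T$ carry i.i.d.\ conductances, so~\eqref{eq:mv} holds on all of them with a single constant $K\prec1$.

\subsection{Tools from Malliavin calculus}
We write $G_e=\beta_e(1)$ with independent Brownian motions $\beta_e$. Let $\E_t$ be the conditional expectation given their past at time $t$, and let $\partial_e=\partial/\partial G_e$. For Malliavin differentiable $X=X(G)$, the variable $\E_t[X]$ is a function of $\beta(t)$ with partial derivatives $\E_t[\partial_eX]$. The Clark--Ocone formula and the Gaussian Poincar\'e inequality read, for $p\ge2$,
\begin{equation}\label{eq:poinc}
d\,\E_t[X]=\sum_e\E_t[\partial_eX]\,d\beta_e,\qquad\|X-\E[X]\|_{L^p(\Omega)}^2\lesssim p\sum_e\|\partial_eX\|^2_{L^p(\Omega)}.
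\end{equation}
The inequality also holds for functions of a Brownian increment over $[s,t]$, with an additional factor $t-s$. We further use the matrix Freedman inequality~\cite{Tropp,BGM} in the following form.

\begin{prop}\label{prop:mart}
Let $Y_t=\sum_e\int_0^tY^e\,d\beta_e$ be a matrix martingale of size at most $L^C$. If $v$ is deterministic and $\int_0^1(\|\sum_eY^{e*}Y^e\|+\|\sum_eY^eY^{e*}\|)\,dt\le v^2$ w.o.p., then $\sup_{t\le1}\|Y_t\|\le v\log L$ w.o.p.
\end{prop}

\section{Proof of main results}\label{sec:proofs}

\subsection{Preliminary estimates}
Set $\da:=a-\bar a$ and
\[\zeta_e:=\big((\ee_\alpha+\nabla\varphi_\alpha)(e)\big)_{1\le\alpha\le d},\qquad b_{e,t}:=\E_t\big[a_0'(G_e)\,\zeta_e\otimes\zeta_e\big].\]
Define $\zeta^\infty,b^\infty$ in the same way from $\varphi^\infty$. We write $[F]_\ell$ for the moving average of a field $F$ over translations in a cube of side $\ell$, where $1\le\ell\le L$.

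\begin{lem}\label{lem:cor}
The following estimates hold.
\begin{enumerate}[(i)]
\item We have $|\zeta_e^\infty|\prec1$ and $\E|b^\infty_{e,t}-b^\infty_{e,s}|^2\lesssim|t-s|$. If $F$ is one of the fields $\zeta^\infty$, $a\zeta^\infty$, $b^\infty_t\otimes b_t^\infty$, then $|[F]_\ell-\E[F]|\prec\ell^{-1}$.
\item We have $|\varphi^\infty_\alpha(x)|\prec\ell+|x|/\ell$. If $\xi$ is deterministic and vanishes near the boundary of the box, then $\nabla^*(\da\xi\ee_\alpha)+H(\xi\varphi_\alpha^\infty)=\nabla^*f+g$ on $\T$, with
\[|f(x)|\prec(\ell+|x|/\ell)|\nabla\xi|,\qquad|g(x)|\prec\ell^{-1}|\nabla\xi|+\ell|\nabla^2\xi|,\]
where derivatives of $\xi$ are maximized over $\Bl_2(x)$.
\item We have $|\zeta_e-\zeta_e^\infty|\prec L^{-1/8}$ for $|x_e|\le L/8$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The bound on $\zeta^\infty$ follows from~\eqref{eq:mv} with $r\uparrow\infty$ and the ergodic theorem. The operator $\Kc^\infty=\nabla(\nabla^*a\nabla)^{-1}\nabla^*$ is bounded and symmetric on $\ell^2$. Let $r=|x_e-x_{e'}|/3$ be large. If $f$ is supported in $\Bl_r(x_{e'})$, then~\eqref{eq:mv} gives $|\Kc^\infty f(e)|\lesssim K_{x_e}r^{-d/2}\|f\|_{\ell^2}$. By duality and a second use of~\eqref{eq:mv}, now at $x_{e'}$, we get $|\Kc^\infty_{ee'}|\prec(1+|x_e-x_{e'}|)^{-d}$. Differentiating the corrector equation gives $\partial_{e'}\zeta_e^\infty=-a_0'(G_{e'})\Kc^\infty_{ee'}\zeta_{e'}^\infty$. The derivatives of $b^\infty_{e,t}$ and of $F_e$ thus have the same decay, and the remaining claims follow from~\eqref{eq:poinc}, as $\ell^{-d/2}\le\ell^{-1}$.

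(ii) By (i), $|\varphi^\infty-[\varphi^\infty]_\ell|\prec\ell$ and $|\nabla[\varphi^\infty]_\ell|\prec\ell^{-1}$, which gives the first bound. The flux $\mathsf q=a(\ee_\alpha+\nabla\varphi_\alpha^\infty)-\bar a\ee_\alpha$ is centered and divergence-free. By the discrete Leibniz rule,
\[\nabla^*(\da\xi\ee_\alpha)+H(\xi\varphi_\alpha^\infty)=\sum_i\mathsf q_i(\cdot-\ee_i)\nabla_i^*\xi+\sum_i\nabla_i^*\big(a_i\varphi_\alpha^\infty(\cdot+\ee_i)\nabla_i\xi\big).\]
By (i), $\mathsf q_i=[\mathsf q_i]_\ell+\nabla^*\mathsf s_i$ with $|[\mathsf q_i]_\ell|\prec\ell^{-1}$ and $|\mathsf s_i|\prec\ell$. It remains to insert this and use the Leibniz rule again.

(iii) Take $\ell=L^{1/2}$, and let $\xi$ equal $1$ outside a boundary layer of width $L^{3/4}$, with $|\nabla^j\xi|\lesssim L^{-3j/4}$. Then $w=\varphi_\alpha-\xi\varphi^\infty_\alpha$ solves $Hw=-\nabla^*((1-\xi)\da\ee_\alpha+f)-g$ with $|f|+L|g|\prec1$. All source terms are supported on a fraction $O(L^{-1/4})$ of the torus. The energy estimate and Poincar\'e's inequality give $\fint_\T|\nabla w|^2\prec L^{-1/4}$, and we conclude by~\eqref{eq:mv}.
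\end{proof}

By (iii) and translation invariance, $|\zeta_e|\prec1$ on the whole torus. For the same reason, if $\ell\le L^{1/2}$, the moving averages of $\zeta$, $a\zeta$, $b_t\otimes b_t$ are within $O_\prec(\ell^{-1}+L^{-1/8})$ of the corresponding whole-space expectations.

Next, for $Y\in\mathbb C^{d\times d}$, with sums over the $d$ edges such that $x_e=0$, we define
\[\Qc_t:=\sum_e\E[b^\infty_{e,t}\otimes b^\infty_{e,t}],\qquad\Qc_t(Y):=\sum_e\E|\tr(b^\infty_{e,t}Y)|^2,\qquad\Ss_tY:=\sum_e\E[b^\infty_{e,t}Yb^\infty_{e,t}].\]

\begin{lem}\label{lem:Q}
The tensor $\Qc_t$ is Lipschitz in $t$, and $\Ss_t\Id=\sigma_t\Id$ with $0<\sigma_0\le\sigma_t\le\sigma_1$. There is a positive measure $\mu$ on a finite set $\Theta$ of unit vectors such that $\int\theta\otimes\theta\,d\mu=\Id$ and
\[\Ss_1Y=\sigma_1\int(\theta\cdot Y\theta)\,\theta\otimes\theta\,d\mu,\qquad\Qc_t(Y)\ge\big(1-C(1-t)\big)\sigma_t\int|\theta\cdot Y\theta|^2d\mu.\]
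\end{lem}

\begin{proof}
Since $b^\infty_{e,t}$ is a martingale, $\Qc_t-\Qc_s$ is the covariance of its increments. It is thus nonnegative and $O(t-s)$ for $s\le t$. The matrix $\Ss_t\Id$ commutes with the symmetries of the lattice, hence is scalar, and $\sigma_0>0$ because $\tr b^\infty_{e,0}>0$. The tensor $\Qc_1$ is a positive mixture of tensors $\theta^{\otimes4}$. By Carath\'eodory's theorem, $\Qc_1=\sigma_1\int\theta^{\otimes4}d\mu$ with $\mu$ finitely supported, and the two identities follow by contraction. Finally, the nonnegative form $\Qc_1-\Qc_t$ is $O(1-t)$ and vanishes on the kernel of $\Qc_1$. In finite dimension, it is therefore at most $C(1-t)\Qc_1$.
\end{proof}

\subsection{Reduction to a weakly random operator}
From now on, we fix a frequency $\om$ and a precision $\e$ such that
\begin{equation}\label{eq:param}
\om\ge L^{-\frac1{d+1}+\frac\delta{2d}},\qquad\om^{\frac1{40}}\le\e\le(\log L)^{-C_1}.
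\end{equation}
The exponents in the factors $\Lambda$ below do not depend on $C_1$, and we choose $C_1$ so large that $\Lambda\le\e^{-1/10}$ for each of them. We set
\[\ga:=\om^d,\qquad V:=\ga L^d,\qquad\Phi_n(x):=(1+\om|x|)^{-n},\qquad\Phi:=\Phi_{d+3}.\]
Estimates involving $\Phi_n$ hold for each fixed $n$, and we use finitely many values of $n$. Note that $L^{-1/8}\le\om^{1/3}$ and $\ga L^{d/2}\ge\om^{-1}$.

We measure volume in units of the wavelength: $\int_x:=\ga\sum_{x\in\T}$, with associated norms $\|\cdot\|_p$. The kernel $X(x,y)$ of an operator is taken with respect to this measure, so it is $\ga^{-1}$ times the matrix element. The norms $\ell^p$ refer to the counting measure. Fourier symbols are written in the variable $\kappa=p/\om$, where $p\in(-\pi,\pi]^d$ is the momentum.

Choose real radial $\chi_0,\chi_1\in C_c^\infty(\R^d)$ such that $\frac{2\nu}{\pi^2}|\kappa|^2+\chi_0(\kappa)^2\ge2$, and $\chi_1=1$ on the support of $\chi_0$. Let $W$ and $\Pi$ be the multipliers with symbols $\om\chi_0$ and $\chi_1$. Then $|\nabla^j\Pi(x,y)|\lesssim\om^j\Phi_n(x-y)$, and
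\begin{equation}\label{eq:coerc}
R^{-1}:=H-\om^2+W^2\,\ge\,\tfrac\nu2\nabla^*\nabla+\om^2.
\end{equation}
Define $\bar R$ likewise with $\bar a$ in place of $a$, and set
\[h:=1-WRW,\qquad h_0:=1-W^2\bar R,\qquad B:=\nabla\bar RW,\qquad\Kc:=\nabla R\nabla^*.\]
Since $H-\om^2=R^{-1}-W^2$, the Birman--Schwinger principle shows that $N(\om^2)$ is the number of nonpositive eigenvalues of $h$. Two applications of the resolvent identity, together with $B=\Pi B$, give
\begin{equation}\label{eq:T}
h=h_0+B^*\Tc B,\qquad\Tc:=\Pi(\da-\da\Kc\da)\Pi.
\end{equation}
The operator $\Tc$ is the operator-valued commutator mentioned in the introduction. It is real, symmetric, and uniformly bounded, and
\begin{equation}\label{eq:dT}
\partial_e\Tc=a_0'(G_e)\,v_ev_e^{T},\qquad v_e:=\Pi(1-\da\Kc)1_e,\qquad\partial_{e'}v_e=-a_0'(G_{e'})\Kc_{e'e}v_{e'}.
\end{equation}

The symbol of $h_0$ is small only near the sphere $\Sigma=\{\bar a|\kappa|^2=1\}$, where $\chi_0^2\ge1$. Hence
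\begin{equation}\label{eq:ell}
h_0^2+B^*B\ge c.
\end{equation}
We shall follow the martingale $\Tc_t:=\E_t[\Tc]$, which satisfies $d\Tc_t=\sum_eA_{e,t}\,d\beta_e$ with $A_{e,t}:=\E_t[\partial_e\Tc]$. Its covariance, and a deterministic approximation of it, are
\[\Cc_t(x_1,\ldots,x_4):=\sum_eA_{e,t}(x_1,x_2)\otimes A_{e,t}(x_3,x_4),\qquad\Cc_t^0(x_1,\ldots,x_4):=\ga\,\Qc_t\int_y\prod_{j=1}^4\Pi(x_j,y).\]

\begin{lem}\label{lem:R}
If $w=R(\nabla^*f+\om g)$, then
\begin{align}
\|\Phi_n^{-1}(\nabla w,\om w)\|_2&\lesssim\|\Phi_n^{-1}(f,g)\|_2,\label{eq:CT}\\
\|(\nabla w,\om w)\|_\infty&\lesssim(K\log L)^{1+\frac d2}\big(\|(f,g)\|_\infty+\|(f,g)\|_2\big).\label{eq:Lip}
\end{align}
\end{lem}

\begin{proof}
Test the equation with $\varpi^2w$, where $\varpi=(1+c'\om|x|)^n$. We have $|\nabla\varpi|\lesssim c'\om\varpi$, and Schur's test gives $\|\varpi W^2\varpi^{-1}-W^2\|\lesssim c'\om^2$. For small $c'$, these errors are absorbed by~\eqref{eq:coerc}, which proves~\eqref{eq:CT}.

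Next, $Hw=\nabla^*f+g'$ with $\|g'\|_\infty\lesssim\om\|g\|_\infty+\om^2\|w\|_\infty$. In a ball $\Bl_r(x)$ with $r\le\om^{-1}$, we can write $g'=\nabla^*f'$ with $|f'|\lesssim r\|g'\|_\infty$. Split $f+f'$ over dyadic annuli around $x$ and solve the corresponding Dirichlet problems in $\Bl_r(x)$. Applying the energy estimate and~\eqref{eq:mv} to each solution, and~\eqref{eq:mv} to the harmonic remainder, we get
\[|\nabla w(x)|\lesssim K\log L\,\big(\|f\|_\infty+r\|g'\|_\infty+(r\om)^{-\frac d2}\|\nabla w\|_2\big).\]
This is trivially true for $r<1$ as well. Since $\om\|w\|_\infty\lesssim\|\nabla w\|_\infty+\om\|w\|_2$, the choice $r\om=c/(K\log L)$ lets us absorb $\|\nabla w\|_\infty$, and~\eqref{eq:Lip} follows.
\end{proof}

\begin{prop}\label{prop:red}
We have $\om\|(R-\bar R)W\|\prec\om^{1/3}$, and
\begin{align}
|\Tc(x,y)|&\prec\om^{\frac13}\Phi_n(x-y),\label{eq:Tsmall}\\
|v_e(y)-\ga\Pi(y,x_e)\zeta_e|&\prec\om^{\frac13}\ga\,\Phi_n(y-x_e),\label{eq:v}\\
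|A_{e,t}(x,y)-\ga\Pi(x,x_e)\Pi(y,x_e)b_{e,t}|&\prec\om^{\frac13}\ga\,\Phi_n(x-x_e)\Phi_n(y-x_e),\label{eq:A}\\
|(\Cc_t-\Cc_t^0)(x_1,\ldots,x_4)|&\prec\om^{\frac13}\ga\,\Phi_n(\diam\{x_1,\ldots,x_4\}).\label{eq:C}
\end{align}
\end{prop}

\begin{proof}
Let $\xi_0=\Pi(\cdot,0)$ and $u=-R\nabla^*(\da\xi_0\ee_\alpha)$. Let $\xi$ be a smooth truncation of $\xi_0$ to $\Bl_{L/3}$, equal to $\xi_0$ on $\Bl_{L/4}$. By Lemma~\ref{lem:cor}(ii) with $\ell=\om^{-1/2}$, we have $\om|\xi\varphi^\infty_\alpha|\prec\om^{1/2}\Phi_n$, and the two-scale error $w=u-\xi\varphi_\alpha^\infty$ has the form $R(\nabla^*f+\om g)$ with $|(f,g)|\prec\om^{1/2}\Phi_n$. Lemma~\ref{lem:R} gives
\[|(\nabla w,\om w)|\prec\om^{\frac12}\min\{1,\ga^{-\frac12}\Phi_{3dn}\}\le\om^{\frac13}\Phi_n.\]
In view of Lemma~\ref{lem:cor}(iii) and the decay of $\xi_0$, this implies
\begin{equation}\label{eq:2sc}
|\nabla u-\xi_0\nabla\varphi_\alpha|+\om|u|\prec\om^{\frac13}\Phi_n.
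\end{equation}
The columns of the kernel of $-R\nabla^*\da\Pi$ are translates of $u$ in law, and $(R-\bar R)W=-R\nabla^*\da\Pi B$. The first claim follows by Schur's test. Next, $v_e(0)\cdot\ee_\alpha=\ga(\xi_0\ee_\alpha+\nabla u)(e)$. This gives~\eqref{eq:v}, and hence~\eqref{eq:A} by~\eqref{eq:dT}.

By~\eqref{eq:2sc} and~\eqref{eq:A}, up to admissible errors, $\Tc(x,0)\ee_\alpha$ and $\Cc_t$ are equal to
\[\int_y\Pi(x,y)\Pi(y,0)\,\Xi_\alpha(y)\qquad\text{and}\qquad\ga\int_y\prod_{j=1}^4\Pi(x_j,y)\sum_{e:x_e=y}b_{e,t}\otimes b_{e,t}.\]
As $\Pi$ varies on the scale $\om^{-1}$, replacing the random fields by their averages $[\cdot]_\ell$ costs a relative error $O_\prec(\om\ell)$. These averages are within $O_\prec(\ell^{-1}+L^{-1/8})$ of $0$ and of $\Qc_t$, respectively. This proves~\eqref{eq:Tsmall} and~\eqref{eq:C}.
\end{proof}

\subsection{Local law}\label{sec:law}
For $|z|\le1$ with $\eta=\Im z>0$, set
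\[h_t(z):=h_0+B^*(\Tc_t-z)B,\qquad\Ga_t(z):=Bh_t(z)^{-1}B^*.\]
By~\eqref{eq:ell}, $\|u\|_2\lesssim\|h_t(z)u\|_2+\|Bu\|_2$, while $\eta\|Bu\|_2^2\le\|u\|_2\|h_t(z)u\|_2$. The inverse thus exists and has norm $O(1/\eta)$. The operator $\Ga=\Ga_t(z)$ is complex symmetric, satisfies $\Ga=\Pi\Ga=\Ga\Pi$, and obeys the Ward identity
\begin{equation}\label{eq:ward}
\Im\Ga=\eta\,\Ga\Ga^*=\eta\,\Ga^*\Ga,\qquad\text{so that}\quad\|\Ga\|\le\eta^{-1}.
\end{equation}
Let $\hat B^\circ,\hat h_0^\circ$ be the limits of the symbols of $B,h_0$ as $\om\downarrow0$, and define
\[m:=\frac1d\int_{\R^d}\frac{|\hat B^\circ|^2}{\hat h_0^\circ-i0}\,\frac{d\kappa}{(2\pi)^d},\qquad\rho:=\Im m=\frac\pi d\int_{\R^d}|\kappa|^2\delta_0(\bar a|\kappa|^2-1)\frac{d\kappa}{(2\pi)^d}=\frac{\pi c_W}{2\bar a}.\]
Given $z$ with $|\Re z|\le\ga$ and $\Im z=\e^{-10}/V\le\ga$, we consider the characteristic
\begin{equation}\label{eq:char}
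z_t:=z+\ga m\int_t^1\sigma_s\,ds,\qquad\eta_t:=\Im z_t,\qquad\tau_t:=\eta_t/\ga,\qquad\Ga_t:=\Ga_t(z_t).
\end{equation}
We often omit the index $t$. As $\dot\tau=-\rho\sigma\simeq-1$, we have $1-t\lesssim\tau_t\lesssim1$, as well as
\[\int_0^1\frac{ds}{\tau_s}\lesssim\log L,\qquad\int_0^t\frac{ds}{\tau_s\eta_s^j}\lesssim\frac1{\eta_t^j}\quad(j=1,2).\]
With $\Sc[X]:=\sum_eA_eXA_e$, It\^o's formula reads
\begin{equation}\label{eq:SDE}
d\Ga=-\sum_e\Ga A_e\Ga\,d\beta_e+\Ga\Rc\Ga\,dt,\qquad\Rc:=\Sc[\Ga]-\ga\sigma m\Pi^2.
\end{equation}
The aim of this subsection is the following local law.

\begin{prop}\label{prop:law}
For each $z$ as above, w.o.p., for all $t\in[0,1]$ and $x,y\in\T$,
\[|\Ga_t(x,y)|\lesssim1,\qquad|\Ga_t(x,x)-m\Id|\lesssim\e,\qquad\|\Rc_t\|\lesssim\ga\e.\]
\end{prop}

Its proof uses two auxiliary objects. The first is a resistor network on $I:=\T\times\Theta$, equipped with the product of $\int_x$ and $\mu$. The map $F\mapsto\theta\cdot F(x)$ embeds vector fields isometrically in $L^2(I)$. We extend operators by zero on the orthogonal complement, so that $X(i,j)=\theta\cdot X(x,y)\theta'$ for $i=(x,\theta)$ and $j=(y,\theta')$. For $f:I\to\R$, set
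\[T(i,j):=|\Ga(i,j)|^2,\qquad\Ec(f)=\langle f,\Lc f\rangle:=\tfrac12\iint T(i,j)(f_i-f_j)^2=\tfrac12\|[f,\Ga]\|_\HS^2.\]
Define $\Ec_\Phi$ and $\Lc_\Phi$ likewise with $\Phi(x-y)$ in place of $T$. On mean-zero functions, let
\[\Dc_t:=(\eta_t/\rho)^2\Lc_t,\qquad\Gc_t:=\Dc_t^{-1},\qquad\bar\Gc_t:=\rho/\eta_t+\Gc_0.\]
The second object is the operator $Q$ acting on matrix fields $f:\T\to\mathbb C^{d\times d}$ by
\[Qf(x):=(\Ga f\Ga)(x,x)=\int_y\Ga(x,y)f(y)\Ga(y,x).\]
At time $0$, all of these are deterministic and translation invariant.

\begin{lem}[Initial estimates]\label{lem:init}
We have
\begin{gather}
|\Ga_0(x,x)-m\Id|\lesssim\om^{\frac14},\qquad|\Ga_0(x,y)|\lesssim(1+\om|x-y|)^{-\frac12},\qquad\|Q_0\|\lesssim\om^{\frac18}\ga^{-1},\label{eq:init1}\\
\Lc_\Phi\le C\ga\Lc_0,\qquad\langle f,\Gc_0f\rangle\lesssim\ga^{-1}\|f\|_2^2+\ga\log L\,\|f\|_1^2.\label{eq:init2}
\end{gather}
\end{lem}

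\begin{proof}
The symbol of $\Ga_0$ is $\hat M=\hat B\hat B^*/(\hat h_0+\mathsf t-z_0|\hat B|^2)$, where $\mathsf t$ is the symbol of $B^*\Tc_0B$. By~\eqref{eq:Tsmall}, $\mathsf t$ extends to a real function on $\R^d$ that is $O(\om^{1/4})$ in $C^n$. Thus $\hat M$ has compact support and is uniformly smooth away from $\Sigma$. Near $\Sigma$,
\[\hat M=\frac{\mathsf P}{\mathsf e-z_0}=i\,\mathsf P\int_0^\infty e^{-is(\mathsf e-z_0)}ds,\qquad\mathsf P(\kappa)=\frac{\kappa\otimes\kappa}{|\kappa|^2}+O(\om),\]
where $\mathsf e$ is real and $O(\om^{1/4})$-close in $C^n$ to a radial function with a simple zero on $\Sigma$. Note that $|z_0|\simeq\Im z_0\simeq\ga$. Since $|\nabla^n\hat M|\lesssim\ga^{-n-1}$ and $\ga\om L\ge L^{\delta/2}$, Poisson summation replaces the sums over momenta below by integrals, with error $O(L^{-10d})$. The first bound in~\eqref{eq:init1} then follows from the coarea formula, Plemelj's formula, and rotational symmetry.

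Write $\om(x-y)=r\hat x$ with $r\ge1$ and $|\hat x|=1$. The phase $r\hat x\cdot\kappa-s\mathsf e(\kappa)$ is nonstationary in $\kappa$ unless $s\simeq r$. In the variables $(s/r,\kappa)$ it has a single critical point, which is nondegenerate because $\{\mathsf e=0\}$ has nonzero curvature. The amplitude $e^{isz_0}$ has bounded derivatives in $s/r$ there. Stationary phase in dimension $d+1$ gives $|\Ga_0(x,y)|\lesssim r^{-(d-1)/2}$ and, for $r\simeq1/\ga$,
\[\Ga_0(x,y)=\mathsf c\,r^{-\frac{d-1}2}\big(\hat x\otimes\hat x+O(\om^{\frac14})\big),\qquad|\mathsf c|\simeq1.\]
Choose a unit vector that is orthogonal to no element of $\Theta$. If $\ga\om(x-y)$ lies in a small fixed ball around it, then $T_0(i,j)\gtrsim\ga^{d-1}$ for all $\theta,\theta'$. Keeping only these conductances, we bound $\Lc_0$ from below by the operator equal to $c\ga^{-1}\min\{1,|\kappa|^2/\ga^2\}$ on functions of $x$, and to $c\ga^{-1}$ on their orthogonal complement. This implies~\eqref{eq:init2}, because $\Phi$ has a bounded second moment and $V^{-1}\sum_{0<|\kappa|\le\ga}|\kappa|^{-2}\lesssim\log L$.

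It remains to bound the symbol of $Q_0$, that is, $\int\hat M(\kappa+\kappa')\otimes\hat M(\kappa)\,d\kappa$. Terms involving the smooth part of $\hat M$ are $O(\log L)$. For $|\kappa'|\le c$, the phase $s\mathsf e(\kappa+\kappa')+s'\mathsf e(\kappa)$ has gradient $\gtrsim s+s'$, so the remaining term is $O(1)$. Let now $|\kappa'|\ge c$. The region where $\kappa$ or $\kappa+\kappa'$ is at distance at least $C\om^{1/4}$ from $\Sigma$ contributes $O(\om^{-1/4}\log L)$. Elsewhere $|2\kappa\cdot\kappa'+|\kappa'|^2|\lesssim\om^{1/4}$, which confines the directions of $\kappa$ and of $\kappa+\kappa'$ to sets of measure $O(\om^{1/8})$. The integral of $|\hat M|^2$ along any ray is $O(1/\ga)$, and the Cauchy--Schwarz inequality concludes.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:law}]
Let $t_*\le1$ be the first time at which one of the following bounds fails:
\begin{gather}
|A_{e}(x,y)|<\e^{-1}\ga\,\Phi(x-x_e)\Phi(y-x_e),\qquad|\Cc-\Cc^0|<\e^{10}\ga\,\Phi_{3d+3}(\diam),\label{eq:S1}\\
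|\Ga(x,y)-\Ga_0(x,y)|<\e,\qquad\Gc<(\log L)\,\bar\Gc,\qquad\|Q\|<\e^{\frac23}/\eta.\label{eq:S2}
\end{gather}
By Proposition~\ref{prop:red}, the bounds~\eqref{eq:S1} hold w.o.p., with a margin, on any polynomially fine grid of times. They extend to all $t\in[0,1]$, since $\partial_e\Tc$ is an $L^C$-Lipschitz function of $G$ and Brownian paths are H\"older continuous. The bounds~\eqref{eq:S2} hold at time $0$. We shall improve each of them on $[0,t_*]$ w.o.p., so that none of them ever fails. The proposition then follows from Step~1. All processes below are stopped at $t_*$.

\step1 A priori bounds.\\
Set $\Delta(x):=\Ga(x,x)-m\Id$. By~\eqref{eq:S2}, \eqref{eq:init1}, and~\eqref{eq:ward}, we have $\|\Delta\|_\infty\lesssim\e$ and
\begin{equation}\label{eq:ap}
|\Ga(x,y)|^2\lesssim\e^2+1_{\om|x-y|\le\e^{-2}},\qquad\int_jT(i,j)=(1+O(\e))\frac\rho\eta,\qquad|(\Ga X\Ga)(x,y)|\lesssim\frac{\|X\|}\eta.
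\end{equation}
Split $\Sc=\Sc^0+\Sc^1$ according to $\Cc=\Cc^0+(\Cc-\Cc^0)$. If $X=\Pi X\Pi$, then $\Sc^0[X]=\ga\Pi(\Ss X_{\rm d})\Pi$ with $X_{\rm d}(x):=X(x,x)$, and~\eqref{eq:S1} gives $|\Sc^1[X](x,y)|\lesssim\ga\e^{10}\Phi(x-y)\max|X(\cdot,\cdot)|$. In particular,
\begin{equation}\label{eq:R}
\Rc=\ga\Pi(\Ss\Delta)\Pi+\Sc^1[\Ga],\qquad|\Rc(x,y)|\lesssim\ga\e\,\Phi(x-y).
\end{equation}
Let $\|X\|_\Phi^2:=\iint\Phi(x-y)|X(x,y)|^2$. Schur's test and Lemma~\ref{lem:Q} give, for $X=\Pi X\Pi$,
\begin{equation}\label{eq:cov}
(1-C\tau)\ga\sigma\int_i|X(i,i)|^2-C\ga\e^{10}\|X\|_\Phi^2\,\le\,\sum_e|\tr(A_eX)|^2\,\lesssim\,\ga\|X\|_\Phi^2.
\end{equation}
For a function $Y$, we combine the upper bound with~\eqref{eq:ap}, $\|\Ga Y\|_2\le\eta^{-1}\|Y\|_2$, and $\|\Ga Y\|_\infty\lesssim\eta^{-1/2}\|Y\|_2$. Since $\eta\lesssim\e^{40d}$, we obtain
\begin{equation}\label{eq:col}
\sum_e|(\Ga A_e\Ga Y)(x)|^2\lesssim\ga\big(\e^2\eta^{-2}+\e^{-2d}\eta^{-1}\big)\|Y\|_2^2\lesssim\frac{\e^2}{\tau\eta}\|Y\|_2^2.
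\end{equation}
For an operator $Y$ on $L^2(I)$, we also have
\begin{equation}\label{eq:HS}
\|\Ga Y\Ga\|_\HS^2=\eta^{-2}\tr\big((\Im\Ga)Y(\Im\Ga)Y^*\big)\lesssim\eta^{-3}\iint|Y|^2/\Phi.
\end{equation}
Indeed, the integrand of the trace is at most $T_{12}|Y_{23}|^2\Phi_{14}/\Phi_{23}+T_{34}|Y_{14}|^2\Phi_{23}/\Phi_{14}$, where subscripts label the four integration variables. Finally, \eqref{eq:init2} and $\Lc_\Phi\le C$ give $\bar\Gc\le C\eta^{-1}\Lc_\Phi^{-1}$. By~\eqref{eq:S2}, this entails
\begin{equation}\label{eq:EPhi}
\Ec_\Phi(f)\lesssim\eta\log L\,\Ec(f).
\end{equation}

\step2 Proof that w.o.p.
\begin{equation}\label{eq:Gbound}
\Gc_t\le C\Gc_0+\big(1+C\tau_t^{\frac12}+C\e^{\frac13}\big)\rho/\eta_t.
\end{equation}
By~\eqref{eq:SDE}, for fixed $f$, the drift of $\Ec(f)$ is
\[\Re\big\langle[f,\Ga],[f,\Ga\Rc\Ga]\big\rangle_\HS+\tfrac12\iint\sum_e|(\Ga A_e\Ga)(i,j)|^2(f_i-f_j)^2.\]
In the first term, write $[f,\Ga\Rc\Ga]=[f,\Ga]\Rc\Ga+\Ga\Rc[f,\Ga]+\Ga[f,\Rc]\Ga$. By~\eqref{eq:R}, \eqref{eq:HS}, and~\eqref{eq:EPhi}, this term is $O(\Lambda\e/\tau)\Ec(f)$. In the second term, we use the lower bound in~\eqref{eq:cov}, together with
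\begin{align*}
\tfrac12\iiint T(i,k)T(k,j)(f_i-f_j)^2&=(1+O(\e))\tfrac{2\rho}\eta\,\Ec(f)-\|\Lc f\|_2^2,\\
\iint(T\Phi T)(i,j)(f_i-f_j)^2&\lesssim\eta^{-1}\Ec(f)+\eta^{-2}\Ec_\Phi(f)\lesssim\Lambda\eta^{-1}\Ec(f).
\end{align*}
Both follow by splitting $f_i-f_j$ at the intermediate points. When we pass from $\Lc$ to $\Dc$, the leading term $2\ga\sigma\rho\,\Ec(f)/\eta$ cancels with the derivative of $\eta^2$. Writing $d\Dc=\Dc'dt+\sum_e\Dc^ed\beta_e$, we have shown
\begin{equation}\label{eq:Ddrift}
\Dc'\ge-\ga\sigma(\rho/\eta)^2\Dc^2-C(1+\e^{\frac12}/\tau)\Dc.
\end{equation}
Next, $\Dc^ef(i)=-2(\eta/\rho)^2\Re(\Ga A_e\Ga Y)(i,i)$, where $Y(j,i)=\overline{\Ga(j,i)}(f_i-f_j)$ and $\|Y\|_\HS^2=2\Ec(f)$. Applying~\eqref{eq:col} to each column of $Y$ gives
\[\textstyle\sum_e\|\Dc^ef\|_2^2\lesssim\e^2\eta\,\tau^{-1}\langle f,\Dc f\rangle.\]
By~\eqref{eq:S1} and Cauchy--Schwarz, $\|\Dc^ef\|_1\lesssim\e^{-1}\ga\eta^{3/2}\int_y\Phi(y-x_e)\|(\Ga Y)(y,\cdot)\|_2$, so that
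\[\textstyle\sum_e\|\Dc^ef\|_1^2\lesssim\e^{-2}\ga\eta^3\|\Ga Y\|_\HS^2\lesssim\e^{-2}\tau^{-1}\langle f,\Dc f\rangle.\]
As $\Dc^ef$ has mean zero, these two bounds combine with~\eqref{eq:S2} and~\eqref{eq:init2} into
\begin{equation}\label{eq:QV}
\textstyle\sum_e\Dc^e\Gc\Dc^e\le\Lambda\e^2\tau^{-1}\Dc.
\end{equation}
Now $d\Gc=-\Gc(d\Dc)\Gc+\sum_e\Gc\Dc^e\Gc\Dc^e\Gc\,dt$, and $\ga\sigma(\rho/\eta)^2$ is the derivative of $\rho/\eta$. With $\vartheta_t:=C\int_0^t(1+\e^{1/2}/\tau_s)ds\lesssim1$, the bounds~\eqref{eq:Ddrift} and~\eqref{eq:QV} yield
\[e^{-\vartheta_t}\Gc_t\le\Gc_0+\int_0^te^{-\vartheta_s}\,d(\rho/\eta_s)+\mathcal M_t,\qquad d\mathcal M=-e^{-\vartheta}\sum_e\Gc\Dc^e\Gc\,d\beta_e.\]
For deterministic $t'$, the martingale $\bar\Gc_{t'}^{-1/2}\mathcal M_t\bar\Gc_{t'}^{-1/2}$ has quadratic variation at most $\Lambda\e^2$ on $[0,t']$, by~\eqref{eq:QV} and $\Gc_t\le\Lambda\bar\Gc_{t'}$. We apply Proposition~\ref{prop:mart} with $t'=1$ and at the $O(\log L)$ successive times $t'$ at which $\eta$ is halved. This gives $\mathcal M_t\le\Lambda\e\,\bar\Gc_t$ for all $t$, w.o.p. The same dyadic argument is used without mention below. To get~\eqref{eq:Gbound}, it remains to note that $\vartheta_t-\vartheta_s\lesssim\tau_s+\e^{1/3}$ and
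\[\int_0^t\tau_s\,d(1/\eta_s)=\ga^{-1}\log(\tau_0/\tau_t)\lesssim\tau_t^{\frac12}/\eta_t.\]
This improves the second bound in~\eqref{eq:S2}.

\step3 Proof that w.o.p., for all $x,y$,
\begin{equation}\label{eq:L4}
\sum_e|(\Ga A_e\Ga)(x,y)|^2\le\Lambda\e^3/\tau.
\end{equation}
Let $u:I\to\R$ have mean-zero part $u^\circ$. Then $\Ec(u)\ge\frac{2\rho}\eta\|u^\circ\|_2^2-\langle u^\circ,\Gc u^\circ\rangle$ by the spectral theorem, while $\langle u,Tu\rangle\le(1+C\e)\frac\rho\eta\|u\|_2^2-\Ec(u)$ by~\eqref{eq:ap}. We insert~\eqref{eq:Gbound} and~\eqref{eq:init2}, and the leading terms cancel. As $\|u-u^\circ\|_2^2\lesssim\|u\|_1^2/V$ and $\ga\log L+(\eta V)^{-1}\lesssim\e^{10}$, we are left with
\begin{equation}\label{eq:nash}
\langle u,Tu\rangle\lesssim\eta^{-1}(\tau^{\frac12}+\e^{\frac13})\|u\|_2^2+\e^{10}\|u\|_1^2.
\end{equation}
Fix $x$, and let $u(y)=|\Ga(x,y)|^2$ and $U=\int_yu^2$. By~\eqref{eq:SDE} and~\eqref{eq:cov}, the drift of $U$ is at most a constant times
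\[\ga\langle\Phi\ast u,Tu\rangle+U^{\frac34}\|(\Ga\Rc\Ga)(x,\cdot)\|_4.\]
For the first term, we apply~\eqref{eq:nash} to $u+\Phi\ast u$, using that $T$ has a nonnegative kernel and $\|u\|_1\lesssim1/\eta$. For the second, interpolation between $L^2$ and $L^\infty$ gives $\|(\Ga\Rc\Ga)(x,\cdot)\|_4\lesssim\e\tau^{-1}\eta^{-1/4}$. By Young's inequality, the drift is at most
\[C\tau^{-1}\big((\tau^{\frac12}+\e^{\frac13})U+\e^3/\eta\big).\]
For the martingale part of $U$, we apply~\eqref{eq:col} to $Y(y)=u(y)\Ga(x,y)^*$. By~\eqref{eq:ap}, $\|Y\|_2^2=\int u^3\lesssim\e^4/\eta$, so this martingale is at most $\Lambda\e^3/\eta_t$ w.o.p. Splitting at $\om|x-y|=\e^{-3}$ in~\eqref{eq:init1} gives $U_0\lesssim\e^3/\ga$. Since $\int_0^1(\tau^{1/2}+\e^{1/3})\tau^{-1}\lesssim1$, Gronwall's lemma yields $U_t\le\Lambda\e^3/\eta_t$ for all $x$. The claim~\eqref{eq:L4} follows from~\eqref{eq:cov} and Cauchy--Schwarz.

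\step4 Improved bound on $Q$.\\
By~\eqref{eq:SDE},
\begin{equation}\label{eq:dQ}
dQ=(\ga Q\Ss Q+Q')\,dt+\sum_eQ^ed\beta_e,
\end{equation}
where
\[Q'f=\big(\Ga\Rc\Ga f\Ga+\Ga f\Ga\Rc\Ga+\Ga\Sc^1[\Ga f\Ga]\Ga\big)_{\rm d},\qquad Q^ef=-\big(\Ga A_e\Ga f\Ga+\Ga f\Ga A_e\Ga\big)_{\rm d}.\]
Step~1 gives $\|Q\|_{\infty\to\infty}\lesssim1/\eta$, as well as
\begin{equation}\label{eq:Qe}
\|Q'\|_{\infty\to\infty}\lesssim\frac\e{\tau\eta},\qquad\sum_e|Q^ef(x)|^2\lesssim\frac{\e^2}{\tau\eta}\int_y|f(y)|^2|\Ga(y,x)|^2.
\end{equation}
The operators $Q'$ and $Q^e$ are symmetric for the bilinear pairing $\int\tr(fg)$. By duality and interpolation, $\|Q'\|\lesssim\e/(\tau\eta)$. By the same symmetry, both $\sum_eQ^{e*}Q^e$ and $\sum_eQ^eQ^{e*}$ have norm $O(\e^2/(\tau\eta^2))$. Integrating~\eqref{eq:dQ} and using~\eqref{eq:S2}, \eqref{eq:init1}, and Proposition~\ref{prop:mart}, we find $\|Q_t\|\le\Lambda\e/\eta_t$ w.o.p. This improves the third bound in~\eqref{eq:S2}.

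\step5 Conclusion.\\
By~\eqref{eq:SDE}, \eqref{eq:R}, and~\eqref{eq:L4},
\[d\Delta=(\ga Q\Ss\Delta+\mathsf r)\,dt+\sum_e\Delta^ed\beta_e,\qquad\|\mathsf r\|_\infty\lesssim\frac{\e^{10}}\tau,\qquad\sum_e|\Delta^e(x)|^2\le\frac{\Lambda\e^3}\tau.\]
As long as $\tau\ge1/\log L$, Gronwall's lemma loses only a factor $\Lambda$ and gives $\|\Delta\|_\infty\le\Lambda\e^{3/2}$. At later times, we remove the linear term by a change of unknown,
\[\tilde\Delta:=(1-P)^{-1}\Delta,\qquad P_t:=\ga Q_t\int_t^1\Ss_s\,ds.\]
We first show that
\begin{equation}\label{eq:stab}
\|(1-P)^{-1}\|_{\infty\to\infty}\lesssim\log L\qquad\text{if $\tau\le1/\log L$}.
\end{equation}
Let $P^\circ=\ga(1-t)Q\Ss_1$ and $[f]=\max_{(x,\theta)\in I}|\theta\cdot f(x)\theta|$. By Lemma~\ref{lem:Q} and~\eqref{eq:ap}, $\|P^\circ f\|_\infty\lesssim[f]$, and
\[[P^\circ f]\le\ga(1-t)\sigma_1(1+C\e)\tfrac\rho\eta\,[f]\le(1+C\e+C\tau)[f].\]
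Since $\|P-P^\circ\|_{\infty\to\infty}\lesssim\tau$, we deduce $\|P^j\|_{\infty\to\infty}\lesssim(1+C/\log L)^j$. On the other hand, $\|P\|\le\frac12$ by~\eqref{eq:S2}, so $\|P^j\|_{\infty\to\infty}\lesssim L^{d/2}2^{-j}$. Using the first bound for $j\le d\log L$ and the second beyond, we obtain~\eqref{eq:stab}.

By~\eqref{eq:dQ}, $dP=(-\ga Q\Ss(1-P)+P')\,dt+\sum_eP^ed\beta_e$, where $P'$ and $P^e$ are defined as $P$ with $Q'$ and $Q^e$ in place of $Q$. When we differentiate $(1-P)\tilde\Delta=\Delta$, the terms containing $\ga Q\Ss$ cancel exactly:
\[d\tilde\Delta=(1-P)^{-1}\Big(\mathsf r+P'\tilde\Delta+\sum_eP^e\tilde\Delta^e\Big)dt+\sum_e\tilde\Delta^ed\beta_e,\qquad\tilde\Delta^e=(1-P)^{-1}(\Delta^e+P^e\tilde\Delta).\]
We know that $\|\tilde\Delta\|_\infty\le\Lambda\e$. By~\eqref{eq:Qe}, \eqref{eq:stab}, and Minkowski's inequality, $\|P'\tilde\Delta\|_\infty\le\Lambda\e^2/\tau$ and $\sum_e|\tilde\Delta^e(x)|^2\le\Lambda\e^3/\tau$. By~\eqref{eq:cov} and Cauchy--Schwarz, the kernel of $P^e$ satisfies
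\[\int_y\Big(\sum_e|P^e(x,y)|^2\Big)^\frac12\lesssim\eta\int_y|\Ga(x,y)|\Big(\sum_e|(\Ga A_e\Ga)(x,y)|^2\Big)^\frac12\lesssim\tau^{-\frac12}.\]
The whole drift of $\tilde\Delta$ is therefore at most $\Lambda\e^{3/2}/\tau$. After integration, $\|\tilde\Delta\|_\infty$, and hence $\|\Delta\|_\infty$, are at most $\Lambda\e^{3/2}$ w.o.p.

Now~\eqref{eq:R} gives $\|\Rc\|\le\Lambda\ga\e^{3/2}$. Integrating~\eqref{eq:SDE} with the help of~\eqref{eq:ap} and~\eqref{eq:L4}, we conclude that $|\Ga(x,y)-\Ga_0(x,y)|\le\Lambda\e^{3/2}$ w.o.p. This improves the first bound in~\eqref{eq:S2} and ends the proof.
\end{proof}

\subsection{Local Weyl law and delocalization}
In this subsection, $\eta=\e^{-10}/V$. We define the log-determinant $\Zc(z):=\tr\log h_1(z)$. The spectrum of $h_1(z)$ lies in the closed lower half-plane and avoids $0$, and we take arguments in $[-\pi,0]$.

\begin{lem}\label{lem:count}
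W.o.p., we have
\begin{equation}\label{eq:NZ}
N(\om^2)=-\tfrac1\pi\Im\Zc(i\eta)+O(\e^{-10}),
\end{equation}
and, for all $|s|\le\ga/2$,
\begin{equation}\label{eq:locweyl}
N((1+s)\om^2)-N(\om^2)=\tfrac d2\bar N(\om^2)\,s+O(\e|s|V+\e^{-10}).
\end{equation}
\end{lem}

\begin{proof}
We first count the eigenvalues of the pencil $h-sB^*B$, and then compare with $H$.

\step1 The pencil.\\
Let $\nn(s)$ be the number of nonpositive eigenvalues of $h-sB^*B$, so that $\nn(0)=N(\om^2)$. This function is nondecreasing and right-continuous. The polynomial $\det h_1(z)$ has only real roots $s_j$, and $-\Zc'(z)=\tr\Ga_1(z)=\sum_j(s_j-z)^{-1}$. Letting $z$ tend to the real axis, we find an integer $\nn_0$ such that
\[\nn(s)=\nn_0+\#\{j:s_j\le s\},\qquad-\tfrac1\pi\Im\Zc(s+i\eta)=\nn_0+\tfrac1\pi\sum_j\operatorname{arccot}\tfrac{s_j-s}\eta,\]
where $\operatorname{arccot}$ takes values in $(0,\pi)$. Since $|\operatorname{arccot}u-\pi1_{u\le0}-\frac u{1+u^2}|\lesssim\frac1{1+u^2}$, this gives
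\[|\nn(s)+\tfrac1\pi\Im\Zc(s+i\eta)|\lesssim\eta\,|\tr\Ga_1(s+i\eta)|.\]
By Proposition~\ref{prop:law} on a fine grid, w.o.p., $\tr\Ga_1(s+i\eta)=(dm+O(\e))V$ for all $|s|\le\ga$. This proves~\eqref{eq:NZ}. Integrating $\Zc'$, we also get
\begin{equation}\label{eq:pencil}
\nn(s)-\nn(0)=\tfrac{dc_W}{2\bar a}Vs+O(\e|s|V+\e^{-10}).
\end{equation}

\step2 Comparison.\\
By the Birman--Schwinger principle, $N((1+s)\om^2)$ is the number of nonpositive eigenvalues of $h^s:=1-W(R^{-1}-s\om^2)^{-1}W$. We expand in $s$, and use Proposition~\ref{prop:red} and the identity $\om^2W^2\bar R^2=\bar aB^*B-(1-h_0)h_0$. W.o.p., in operator norm,
\[h^s=h-s\bar aB^*B+s(1-h_0)h_0+O(|s|\om^{\frac14}).\]
Let $U_\pm:=1+\frac s2(1-h_0)\pm\e|s|h_0$. As $\|h-h_0\|\lesssim\om^{1/4}$ w.o.p.\ by~\eqref{eq:Tsmall}, we find
\[U_\pm\big(h-(\bar as\mp\e|s|)B^*B\big)U_\pm=h^s\pm\e|s|\big(B^*B+2h_0^2\big)+O(|s|\om^{\frac14}).\]
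By~\eqref{eq:ell}, these two operators bound $h^s$ from above and from below. Sylvester's law of inertia then gives
\[\nn(\bar as-\e|s|)\le N((1+s)\om^2)\le\nn(\bar as+\e|s|),\]
and~\eqref{eq:locweyl} follows from~\eqref{eq:pencil}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:weyl}]
Take $\e=(\log L)^{-C_1}$, and let $\om^2$ run over a grid of mesh $L^{-10d}$ in $\mathcal I_L$. For $C_0$ large, \eqref{eq:param} is satisfied, and the above results hold w.o.p.\ at all grid points at once. Cut $[E,E']$ into consecutive intervals of relative length $\ga/4$, with $\ga$ evaluated at the left endpoint, the last interval being possibly shorter. Apply~\eqref{eq:locweyl} to each of them. On the full intervals, the additive error $\e^{-10}$ is absorbed in the relative error, as $\ga V\ge\om^{-2}$. Summing yields~\eqref{eq:weyl}.

Let now $H\psi=E\psi$ with $\|\psi\|_{\ell^2}=1$, let $\om^2$ be the grid point nearest to $E$, and set $u=W\psi$. Up to errors $O(L^{-9d})$, we have $\psi=RWu$ and $hu=0$. Since $\|h_1(i\eta)^{-1}\|\lesssim L^d$, it follows that $Bu=-i\eta\Ga_1(i\eta)Bu+O(L^{-7d})$. By Proposition~\ref{prop:law} and~\eqref{eq:ward},
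\[\|Bu\|_\infty\lesssim(\eta\ga)^{\frac12}\|Bu\|_{\ell^2}+L^{-7d}\lesssim\om\,\e^{-5}L^{-\frac d2}.\]
The resolvent identity gives $(\nabla RWu)(e)=v_e^TBu$, and $\|v_e\|_{\ell^1}\prec1$ by~\eqref{eq:v}. Hence $\|\nabla\psi\|_\infty\le\Lambda\om\e^{-5}L^{-d/2}$. Averaging $E\psi=\nabla^*a\nabla\psi$ over cubes of side $\om^{-1}$ shows that $\|\psi\|_\infty\lesssim\om^{-1}\|\nabla\psi\|_\infty$, which proves~\eqref{eq:deloc}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:loc}]
By the Borel--Cantelli lemma, the conclusions of Theorem~\ref{th:weyl} hold almost surely for all large $L$. Given a small $E$, choose $L$ with $\log L\simeq E^{-1/C_0}$ and $[\frac E2,2E]\subset\mathcal I_L$, and let $F(\lambda)=e^{-L(\lambda-E)^2}$. The theorem bounds the diagonal matrix elements of $F(H)$ by $C(\log L)^{2C_0}L^{-1/2}$. On $[0,4d]$, the function $F$ is within $e^{-cL}$ of a polynomial of degree $L/8$. The same bound therefore holds for the operator on $\Z^d$ at all sites $|x|\le L/4$. Thus $|\psi(x)|^2\le L^{-1/3}$ there, and it remains to sum over $|x|\le L^{1/(6d)}$.
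\end{proof}

\subsection{Eigenvalue fluctuations}
We can now apply It\^o's formula to the log-determinant.

\begin{proof}[Proof of Theorem~\ref{th:fluct}]
Take $\e=\om^{1/40}$ and $z=i\e^{-10}/V$ in~\eqref{eq:char}. The process $\Zc_t:=\tr\log h_t(z_t)$ starts from a deterministic value, ends at $\Zc(z)$, and satisfies
\begin{equation}\label{eq:dZ}
d\Zc_t=\sum_e\tr(\Ga A_e)\,d\beta_e+\Wc_t\,dt,\qquad\Wc_t:=\ga\sigma m\tr\Ga-\tfrac12\sum_e\tr(\Ga A_e\Ga A_e).
\end{equation}
The kernels of $\Ga$ and $\Rc$ are surely bounded by $L^C$, so the estimates of Proposition~\ref{prop:law} also hold in the sense of $\prec$.

\step1 The martingale part.\\
By~\eqref{eq:A}, $\Ga=\Pi\Ga\Pi$, and Proposition~\ref{prop:law},
\[\tr(\Ga A_e)=\ga\tr\big(b_{e,t}\Ga(x_e,x_e)\big)+O_\prec(\ga\om^{\frac13})=\ga m\tr b_{e,t}+O_\prec(\ga\e).\]
The variational definition of $\bar a_L$ gives $\partial_e(dL^d\bar a_L)=a_0'(G_e)|\zeta_e|^2$. By the Clark--Ocone formula,
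\begin{equation}\label{eq:XL}
X_L=\frac{L^{-\frac d2}}{d\bar a}\sum_e\int_0^1\tr b_{e,t}\,d\beta_e.
\end{equation}
The Burkholder--Davis--Gundy inequality now shows that $X_L\prec1$, and that the martingale part of $\Zc_1$ equals $\ga L^{d/2}(d\bar am\,X_L+O_\prec(\e))$.

\step2 Concentration of the drift.\\
We view $\Wc_t$ as a function of $\beta(t)$. Since $\partial_{e'}\Ga=-\Ga A_{e'}\Ga$,
\[\partial_{e'}\Wc_t=\tr(A_{e'}\Ga\Rc\Ga)-\sum_e\tr\big(\Ga(\partial_{e'}A_e)\Ga A_e\big).\]
The choice of the characteristic has made the small operator $\Rc$ appear in the first term. We have $\iint|A_e(x,y)|\prec\ga$, and~\eqref{eq:ward} gives $|(\Ga\Rc\Ga)(x,y)|\prec\e/\tau$. The first term is therefore $O_\prec(\ga\e/\tau)$.

For the second term, \eqref{eq:CT} and Cauchy--Schwarz give $\sum_e|\Kc_{ee'}|\lesssim\ga^{-1/2}$. By~\eqref{eq:dT} and $\|v_e\|_{\ell^1}\prec1$, this implies
\[\sum_e\iint|\partial_{e'}A_e(x,y)|\prec\ga^{\frac12},\]
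so the second term is $O_\prec(\ga^{3/2})$. The Poincar\'e inequality~\eqref{eq:poinc} then yields
\[\int_0^1|\Wc_t-\E[\Wc_t]|\,dt\prec\ga L^{\frac d2}\int_0^1\frac\e{\tau_t}\,dt\lesssim\e\ga L^{\frac d2}\log L.\]

\step3 Proof of~\eqref{eq:count}.\\
We insert Steps~1 and~2 into~\eqref{eq:dZ} and use~\eqref{eq:NZ}. The error there is admissible, as $\e^{-10}\le\e\ga L^{d/2}$. Since $d\bar a\rho/\pi=\frac d2c_W$, we obtain
\begin{equation}\label{eq:Nfl}
N(\om^2)-\E[N(\om^2)]=-\tfrac d2\bar N(\om^2)L^{-\frac d2}\big(X_L+O_\prec(\e)\big).
\end{equation}
As $\Lambda\e\le\om^{1/50}$, this proves~\eqref{eq:count}.

\step4 Proof of~\eqref{eq:path}.\\
Given $k$ in~\eqref{eq:range}, choose $\om^2:=\inf\{E:\E[N(E)]\ge k\}$. By ellipticity, $\om\simeq k^{1/d}/L$, so~\eqref{eq:param} holds. Taking expectations in~\eqref{eq:locweyl} and letting $s\uparrow0$, we get $\E[N(\om^2)]=k+O(\e^{-10})$. Adding~\eqref{eq:Nfl} to~\eqref{eq:locweyl}, we find w.o.p., for all $|s|\le\ga/2$,
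\[N((1+s)\om^2)-k=\tfrac d2\bar N(\om^2)\Big(s-L^{-\frac d2}X_L+O\big(\e|s|+\Lambda\e L^{-\frac d2}\big)\Big).\]
The left-hand side is nonnegative if and only if $\lambda_k\le(1+s)\om^2$. As $|X_L|\le\Lambda$ w.o.p.\ and $\Lambda L^{-d/2}\le\ga/4$, it follows that
\[\lambda_k=\om^2\big(1+L^{-\frac d2}X_L+O_\prec(\e L^{-\frac d2})\big).\]
In particular, $\E[\lambda_k]=\om^2(1+O(\Lambda\e L^{-d/2}))$. Dividing the two relations and taking the maximum over $k$ proves~\eqref{eq:path}.

\step5 Proof of~\eqref{eq:clt}.\\
By Lemma~\ref{lem:cor} with $\ell=L^{1/2}$, the quadratic variation of the martingale~\eqref{eq:XL} is $\varsigma^2+O_\prec(L^{-1/8})$, where
\begin{equation}\label{eq:var}
\varsigma^2:=\frac1{(d\bar a)^2}\int_0^1\Qc_t(\Id)\,dt=\frac1{d\bar a^2}\int_0^1\E\Big[\E_t\big[a_0'(G_e)|\zeta^\infty_e|^2\big]^2\Big]dt\,>\,0.
\end{equation}
Write $X_L$ as a Brownian motion evaluated at this quadratic variation, and compare it with the same motion at time $\varsigma^2$. Optional stopping gives $W_2(X_L;\mathcal N(0,\varsigma^2))^2\le\Lambda L^{-1/8}$. Together with~\eqref{eq:path}, this proves~\eqref{eq:clt}.
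\end{proof}

\end{document}
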